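\documentclass[12pt]{extarticle}

\usepackage{amsthm,amssymb,amsmath}
\usepackage{enumerate,geometry}

\title{Tight Bounds on the Probabilistic Degrees of Symmetric Boolean Functions in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\pdeg}{\mathrm{pdeg}}
\newcommand{\spec}{\mathrm{Spec}\,}
\newcommand{\per}{\mathrm{per}}
\newcommand{\OR}{\mathrm{OR}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Ns}{\mathsf{N}}
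\newcommand{\mbf}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}

\begin{document}

\maketitle

\begin{abstract}
We determine, up to absolute constant factors, the probabilistic degree of every symmetric Boolean function over every field of characteristic $0$, for every error. If $f$ is a non-constant symmetric function of $n$ variables, $t$ is the least integer such that $f$ is constant on the Hamming weights in $[t,n-t]$, and the error is $2^{-m}\in[2^{-n},1/3]$, then the answer is
\[
\Theta\big(\sqrt{tm}+m\log(2n/m)\big).
\]
This removes all the polylogarithmic factors from the characterization of Srinivasan, Tripathi and Venkitesh (2019), which had previously been done only in fixed positive characteristic. In particular, the OR function has probabilistic degree $\Theta(\log n)$ over the reals for constant error. The best earlier lower bound was $(\log n)^{1/2-o(1)}$.
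\end{abstract}

\section{Introduction}

Many results in circuit complexity, pseudorandomness and algorithm design begin by replacing a Boolean function with a random polynomial of low degree. The resulting measure of complexity goes back to Razborov~\cite{Razbo}.

\begin{definition}[Probabilistic polynomial and probabilistic degree]
Let $\F$ be a field and $f:\{0,1\}^n\to\{0,1\}$. A finitely supported random polynomial $\mbf P\in\F[x_1,\ldots,x_n]$ is an \emph{$\eps$-error probabilistic polynomial} for $f$ if $\Pr[\mbf P(a)\ne f(a)]\le\eps$ for every $a\in\{0,1\}^n$. We write $\pdeg^\F_\eps(f)$ for the least $d$ for which there is such a $\mbf P$ that always has degree at most $d$.
\end{definition}

We study this measure for \emph{symmetric} functions, whose value at $x$ depends only on the Hamming weight $|x|$. The following is known.

\begin{itemize}
\item Alman and Williams~\cite{AW} proved the upper bound $O(\sqrt{n\log(1/\eps)})$ for all symmetric functions and all fields. Srinivasan, Tripathi and Venkitesh~\cite{STV} then determined the probabilistic degree of each symmetric function up to $\mathrm{poly}(\log n)$ factors, in every fixed characteristic. They asked whether these factors can be removed.

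\item Srinivasan~\cite{Sri} removed them in fixed \emph{positive} characteristic, by means of a robust version of Heged\H{u}s's lemma. Both \cite{STV} and \cite{Sri} point to the OR function as the obstacle in characteristic $0$.

\item Over the reals, Beigel, Reingold and Spielman~\cite{BRS} and Tarui~\cite{Tarui} showed that $\pdeg_\eps(\OR_n)=O(\log n\cdot\log(1/\eps))$. Bhandari, Harsha, Molli and Srinivasan~\cite{BHMS} sharpened this to $O\big(\log\binom{n}{\le\log(1/\eps)}\big)$. They also proved a nearly matching lower bound in the special case where $1-\mbf P$ is a product of affine forms. For general polynomials, the best lower bound we are aware of is $(\log n)^{1/2-o(1)}+\Omega(\log(1/\eps))$, whose first term is due to Meka, Nguyen and Vu~\cite{MNV} and Harsha and Srinivasan~\cite{HS}.
\end{itemize}

\subparagraph*{Our result.} We close all of these gaps in characteristic $0$. For a symmetric $f$, define $\spec f:[0,n]\to\{0,1\}$ by $f(x)=\spec f(|x|)$. As in~\cite{STV}, let $B(f)$ be the least $k\ge 0$ such that $\spec f$ is constant on the (possibly empty) integer interval $[k,n-k]$. A non-constant $f$ has $1\le B(f)\le\lceil n/2\rceil$. Throughout, $\log$ is to base $2$, and $O(\cdot),\Omega(\cdot),\Theta(\cdot)$ hide only absolute constants.

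\begin{theorem}[Upper bounds on probabilistic degree]
\label{thm:ubd}
Let $\F$ have characteristic $0$, let $f:\{0,1\}^n\to\{0,1\}$ be symmetric and non-constant, and let $\eps\in[2^{-n},1/3]$. Then
\[
\pdeg^\F_\eps(f)=O\left(\sqrt{B(f)\log(1/\eps)}+\log(1/\eps)\cdot\log\frac{2n}{\log(1/\eps)}\right).
\]
\end{theorem}

\begin{theorem}[Lower bounds on probabilistic degree]
\label{thm:lbd}
Under the same hypotheses,
\[
\pdeg^\F_\eps(f)=\Omega\left(\sqrt{B(f)\log(1/\eps)}+\log(1/\eps)\cdot\log\frac{2n}{\log(1/\eps)}\right).
\]
\end{theorem}

For constant error, the answer is therefore $\Theta(\sqrt{B(f)}+\log n)$. Since $B(\OR_n)=1$, the upper bounds of \cite{BRS,Tarui,BHMS} are optimal:
\[
\pdeg^\R_{1/3}(\OR_n)=\Theta(\log n),\qquad
\pdeg^\R_\eps(\OR_n)=\Theta\left(\log\binom{n}{\le\log(1/\eps)}\right).
\]
The results of~\cite{STV} are phrased in terms of a decomposition $f=g\oplus h$ into a periodic part $g$ and a bounded part $h$. If $\per(g)>1$, then $B(f)>n/3$ and our bounds read $\Theta(\sqrt{n\log(1/\eps)})$. Otherwise $B(f)=B(h)$. Our theorems also apply to $g$ and $h$ themselves.

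The lower bound for OR comes from the following inequality. It says that a polynomial which is non-zero at the origin must pay separately for each scale at which it mostly vanishes. Let $\mu_p$ be the distribution on $\{0,1\}^n$ whose coordinates are independent and equal $1$ with probability $p$.

\begin{theorem}
\label{thm:scales}
Let $\F$ have characteristic $0$, and let $P\in\F[x_1,\ldots,x_n]$ have degree at most $d$ and satisfy $P(0)\ne0$. Then
\[
\sum_{\ell\ge1}\ \ln\frac{1}{\Pr_{x\sim\mu_{2^{-\ell}}}[P(x)\ne0]}=O(d).
\]
\end{theorem}

\begin{remark}
Srinivasan and Venkitesh~\cite{SV} showed that if $\pdeg^\R_{1/3}(\OR_n)=(\log n)^{c\pm o(1)}$, then the least probabilistic degree of a Boolean function that depends on all of its $n$ variables is $(\log n)^{c/(c+1)\pm o(1)}$. As $c=1$, this minimum is $(\log n)^{1/2\pm o(1)}$. We do not address the case of a positive characteristic that grows with $n$.
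\end{remark}

\subsection{Proof Outline}

Write $t=B(f)$ and $m=\log(1/\eps)$.

\subparagraph*{Upper bounds.} In characteristic $0$, the construction of~\cite{STV} multiplies both terms of the bound by $\log n$. We avoid this by using a product of two polynomials. The first has degree $O(\sqrt{tm}+m)$ and is correct on inputs of weight $O(t+m)$. It combines sampling with interpolation, as in~\cite{AW}. The second has degree $O(m\log(2n/m))$ and vanishes on heavier inputs. It uses one random sample for each scale of weights, as in~\cite{BRS,Tarui,BHMS}.

\subparagraph*{Lower bounds.} The distributions $\mu_{2^{-\ell}}$ are the ones used in~\cite{MNV,HS,BHMS}. The general lower bounds of~\cite{MNV,HS} rest on polynomial Littlewood--Offord inequalities, which necessarily lose a factor exponential in the degree. We take a different route.

Let $A\subseteq\{0,1\}^n$ be the set where a polynomial of degree $d$ is non-zero. Choose a random set $U$ containing a $u$ fraction of the coordinates, and let $A^U$ be the set of points that agree with some point of $A$ outside $U$. Our main technical result (Theorem~\ref{thm:expansion}) is that
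\[
\E\ln\frac{|A^U|}{|A|}=O(d\,u^{1/3}).
\]
Thus we may differentiate with respect to variables in $U$, chosen as we please, without enlarging the set of non-zeros by much. To prove Theorem~\ref{thm:scales}, we differentiate $P$ down to a non-zero constant, one scale at a time. A potential function ensures that the costs add up to $O(d)$ over all scales.

The proof of Theorem~\ref{thm:expansion} uses a parameter $\beta(E)$ of a set $E\subseteq\{0,1\}^n$, defined by summing its Hilbert function over all degrees. A determinant argument shows that if $\beta(E)/|E|$ is small, then the uniform distribution on $E$ gains little entropy when a few random coordinates are re-randomized. This does not suffice, because $A^U$ may be dominated by the neighbourhood of a tiny part of $A$. We use the submodularity of $\beta$ to find subsets of $A$ with small $\beta$ that are spread evenly over $A^U$. These subsets depend on $U$, and a hybrid argument removes the dependence.

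The closest earlier work on this step is the bound $O(d\sqrt n)$ on the total influence of $A$ in Grebennikov's note~\cite{Gre}, which presents an argument found by GPT-6 Pro, and OpenAI's proof of the same bound for polynomial threshold functions~\cite{OpenAI}. Both exploit the filtration of functions by degree, and the dimension count in our Lemma~\ref{lem:select} is of the same kind as the one in~\cite{Gre}. Lemma~\ref{lem:det} is an entropic counterpart of their estimates, and it uses a discrete analogue of Kane's rotation argument~\cite{Kane}. We do not use any of these results as a black box. Hilbert functions have been a tool for probabilistic degree since the work of Smolensky~\cite{Smo}; see also~\cite{Sri}.

The term $\sqrt{tm}$ needs a separate argument, since the robust Heged\H{u}s lemma of~\cite{Sri} is specific to positive characteristic. We view multiplication by $P$ on the layer of weight $w$ as a matrix whose entries are polynomials in $w$, and we count the zeros of one of its minors.

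\section{Preliminaries}

From now on $\F$ has characteristic $0$, and we drop it from the notation. We identify a polynomial with the function it defines on $\{0,1\}^n$, and we take it to be multilinear. Its \emph{support} is $\supp(P)=\{x\in\{0,1\}^n:P(x)\neq0\}$. We write $U\sim u$ if $U\subseteq[n]$ contains each index independently with probability $u$, and we put $U^c=[n]\setminus U$. A \emph{$U$-fibre} is a subcube obtained by fixing all the coordinates outside $U$. So $A^U$ is the union of the $U$-fibres that meet $A$.

\begin{fact}
\label{fac:basic}
The following hold.
\begin{enumerate}
\item Fixing inputs, negating inputs and negating the output do not increase $\pdeg_\eps$.
\item (Error reduction~\cite{HS}) If $\delta<\eps\le1/3$, then $\pdeg_\delta(f)\le\pdeg_\eps(f)\cdot O(\log(1/\delta)/\log(1/\eps))$.
\item Every function on $\{x:|x|\le k\}$ is the restriction of a polynomial of degree at most $k$.
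\item A non-zero polynomial of degree at most $d$ has support of size at least $2^{n-d}$.
\item A finite union of supports of polynomials of degree at most $d$ over $\F$ is the support of a single polynomial of degree at most $d$ over $\Q$.
\end{enumerate}
\end{fact}

Items 1, 3 and 4 are standard. For item 5, expand the coefficients in a $\Q$-basis of their span. This replaces each polynomial by finitely many rational ones, without changing the union of the supports. Now take a generic rational linear combination. By item 5, we may assume in our lower bounds that all polynomials have rational coefficients.

\subsection{Some previous results}

\begin{lemma}[Bernstein's inequality~\cite{BLM}]
\label{lem:bern}
Let $X$ be a sum of independent mean-zero random variables of absolute value at most $1$, with $\mathrm{Var}(X)\le v$. Then $\Pr[|X|>\theta]\le2\exp(-\theta^2/(2v+2\theta/3))$ for all $\theta>0$. In particular, $\Pr[|X|>2\sqrt{vs}+2s]\le2e^{-s}$ for all $s>0$.
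\end{lemma}

For $z\in\mathbb C$, let $\Ns_z$ be the matrix indexed by $\{0,1\}^n$ with entries
\[
\Ns_z(x,y)=\Big(\frac{1+z}2\Big)^{n-|x\oplus y|}\Big(\frac{1-z}2\Big)^{|x\oplus y|}
=2^{-n}\sum_{S\subseteq[n]}z^{|S|}\chi_S(x)\chi_S(y),
\]
where $\chi_S(x)=\prod_{i\in S}(1-2x_i)$. For $0<\rho<1$, the matrix $\Ns_\rho$ is the usual noise operator, and its rows $\Ns_\rho(x,\cdot)$ are product distributions. We use the same symbol in every dimension.

\begin{lemma}[Bonami's two-point inequality~{\cite[Chapter 9]{OD}}]
\label{lem:bonami}
Let $0<\rho<1$ and $q=1+\rho^{-2}$. Every $g:\{0,1\}\to\R$ satisfies $\|\Ns_\rho g\|_q\le\|g\|_2$, where norms are taken under the uniform distribution.
\end{lemma}

\begin{lemma}[Gottlieb~\cite{Got}, Kantor~\cite{Kan}]
\label{lem:GK}
If $k\le w\le N-k$, then the inclusion matrix of the $k$-subsets against the $w$-subsets of $[N]$ has rank $\binom Nk$ over $\Q$.
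\end{lemma}

\subsection{Entropy}

Entropies $H$ and divergences $\KL$ use natural logarithms. We freely use the chain rule, convexity of $\KL$, data processing and Pinsker's inequality~\cite{CT}. We write $\KL(X\,|\,O\,\|\,\pi)$ for the average, over $O$, of the divergence of the conditional law of $X$ from $\pi$; here $\pi$ may depend on $O$. The variational inequality~\cite{BLM} states that for every $\phi$ with values in $[-\infty,\infty)$,
\begin{equation}
\label{eq:var}
\E\phi(X)\le\KL(X\,\|\,\pi)+\ln\E\nolimits_\pi e^\phi .
\end{equation}

Let $Z,Z'$ be jointly distributed random strings of length $n$, and put
\[
O_i=(Z_1,\ldots,Z_{i-1},Z'_{i+1},\ldots,Z'_n).
\]
Replacing $Z'_i$ by $Z_i$ one coordinate at a time and applying the chain rule gives the \emph{hybrid identity}
\begin{equation}
\label{eq:hybrid}
\KL(Z\,\|\,\pi^n)-\KL(Z'\,\|\,\pi'^{\,n})=\sum_{i=1}^n\Big(\KL(Z_i\,|\,O_i\,\|\,\pi)-\KL(Z'_i\,|\,O_i\,\|\,\pi')\Big).
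\end{equation}

For a random string $X$ of $k$ bits, let $\D(X)=k\ln2-H(X)$ be its divergence from the uniform distribution, and let $\D(X\,|\,O)=k\ln2-H(X\,|\,O)$. For a random $x\in\{0,1\}^n$ and an independent $V\sim\delta$, define
\[
\Delta_\delta(x)=\E\nolimits_V\D(x_V\,|\,x_{V^c})=\D(x)-\E\nolimits_V\D(x_{V^c}).
\]
Dropping coordinates cannot increase $\D$, so $\Delta_\delta(x)$ is non-decreasing in $\delta$.

To \emph{erase} a coordinate is to replace it by $*$. Let $\pi_\delta$ be the distribution on $\{0,1,*\}$ that gives mass $\delta$ to $*$ and mass $(1-\delta)/2$ to each bit. If $Y$ is $x$ with the coordinates in $V$ erased, then
\begin{equation}
\label{eq:erase}
\KL(Y\,\|\,\pi_\delta^n)=\E\nolimits_V\D(x_{V^c})=\D(x)-\Delta_\delta(x).
\end{equation}

\subsection{A lemma on Hilbert functions}

For $E\subseteq\{0,1\}^n$, let $h_k(E)$ be the dimension of the space of restrictions to $E$ of real polynomials of degree at most $k$. Define
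\[
\beta(E)=\sum_{k=0}^{n-1}\big(2h_k(E)-|E|\big).
\]
We call a non-empty set $E$ \emph{$\kappa$-stable} if $\beta(E)\le\kappa|E|$. For example, a subcube of codimension $d$ has $\beta(E)=d|E|$.

Let $\sigma(E)$ be the least possible sum of the degrees of a family of polynomials that restricts to a basis of $\R^E$. Any such basis has at least $|E|-h_k(E)$ members of degree greater than $k$. Equality holds for all $k$ in the \emph{greedy basis}, which is formed by listing the monomials in a fixed order of non-decreasing degree and keeping those that are not spanned, on $E$, by earlier ones. Hence $\sigma(E)=\sum_{k=0}^{n-1}(|E|-h_k(E))$, and so
\begin{equation}
\label{eq:sigma}
\beta(E)=n|E|-2\sigma(E).
\end{equation}

\begin{lemma}
\label{lem:beta}
The function $\beta$ has the following properties.
\begin{enumerate}
\item It is submodular and invariant under the translations $x\mapsto x\oplus a$. It vanishes on $\{0,1\}^n$, and it changes by at most $n$ when a point is added or removed.
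\item $\beta(E)\ge\sum_{i=1}^n\big|\sum_{x\in E}(-1)^{x_i}\big|\ge0$.
\item Let $V\subseteq[n]$. For $y\in\{0,1\}^{V^c}$, put $E_y=\{z\in\{0,1\}^V:(z,y)\in E\}$. Then $\beta(E)\ge\sum_y\beta(E_y)$, where $\beta(E_y)$ is computed in the cube $\{0,1\}^V$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $h_k$ is the rank function of a matroid. It is translation invariant, because translations are affine substitutions. Also $\sigma(\{0,1\}^n)=\sum_{S\subseteq[n]}|S|=n2^{n-1}$. This gives item 1.

For item 2, translate $E$ so that each coordinate is $0$ on at least half of its points. The monomials $\prod_{i:a_i=1}x_i$, for $a\in E$, have a triangular evaluation matrix on $E$ with unit diagonal. So $\sigma(E)\le\sum_{a\in E}|a|$, and (\ref{eq:sigma}) gives the claim.

Item 3 follows from a familiar argument about standard monomials (cf.~\cite{FRR}). For a monomial $M$ in the variables of $V$, let $Y_M$ be the set of all $y$ such that $M$ is in the greedy basis of $E_y$. Let $\mc B_M$ be the greedy basis of $Y_M\subseteq\{0,1\}^{V^c}$. There are $\sum_M|Y_M|=|E|$ products $M\cdot b$ with $b\in\mc B_M$, and we claim that they are independent on $E$.

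Suppose that $\sum_MM\cdot g_M$ vanishes on $E$, where $g_M\in\mathrm{span}\,\mc B_M$. Let $M$ be the last monomial with $g_M\ne0$, and choose $y\in Y_M$ with $g_M(y)\ne0$. Then $M$ is spanned on $E_y$ by earlier monomials, which contradicts $y\in Y_M$.

Summing the degrees of these products gives $\sigma(E)\le\sum_y\sigma(E_y)+\sum_M\sigma(Y_M)$. By (\ref{eq:sigma}), this means $\beta(E)\ge\sum_y\beta(E_y)+\sum_M\beta(Y_M)$. The last sum is non-negative by item 2.
\end{proof}

\section{Upper bounds}

We build the two factors described in the outline and then prove Theorem~\ref{thm:ubd}. All the polynomials here have rational coefficients, so they can be used over $\F$.

\subsection{Inputs of bounded weight}

\begin{lemma}
\label{lem:promise}
Let $W\ge m\ge1$ and $g:\Z\to\Q$. There is a random polynomial $\mbf Q$ of degree $O(\sqrt{Wm})$ such that $\Pr[\mbf Q(x)\ne g(|x|)]\le2^{-m}$ whenever $|x|\le W$.
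\end{lemma}

\begin{proof}
Let $J=\lceil\log(W/m)\rceil$ and $S_0=[n]$. Obtain $S_{j+1}$ from $S_j$ by keeping each element independently with probability $1/2$. Define the linear forms
\[
w_j=\sum_{i\in S_j}x_i,\qquad z_j=w_j-2w_{j+1}\quad(0\le j<J),\qquad z_J=w_J.
\]
Then $|x|=\sum_{j=0}^J2^jz_j$.

Fix $x$ with $|x|\le W$. For $j<J$, the value $z_j$ is a sum of $|x|$ independent $\{0,\pm1\}$-valued variables, each of mean $0$ and variance $2^{-j}$. The value $z_J$ is binomial with mean at most $W2^{-J}\le m$. Put
\[
s_j=m+j+2,\qquad r_j=2\sqrt{W2^{-j}s_j}+2s_j+m .
\]
By Lemma~\ref{lem:bern}, $\Pr[|z_j|>r_j]\le2e^{-s_j}\le2^{-m-j-1}$. So with probability at least $1-2^{-m}$, the vector $(z_0,\ldots,z_J)$ lies in the integer box $\prod_j[-r_j,r_j]$.

On this box, Lagrange interpolation expresses $g(\sum_j2^jz_j)$ as a polynomial in $z_0,\ldots,z_J$, which we take as $\mbf Q$. Its degree is at most
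\[
2\sum_jr_j=O\big(\sqrt{Wm}+m(J+1)^2\big)=O(\sqrt{Wm}).\qedhere
\]
\end{proof}

\subsection{Rejecting inputs of large weight}

\begin{lemma}
\label{lem:gate}
For every integer $k\ge1$, there is a random polynomial $\mbf R$ of degree $O(k\log(2+n/k))$ such that $\mbf R(x)=1$ whenever $|x|\le k$, and $\Pr[\mbf R(x)\ne0]\le2e^{-k/9}$ whenever $|x|>k$.
\end{lemma}

\begin{proof}
Choose $S_\ell\sim2^{-\ell}$ for each integer $0\le\ell\le\log(2+n/k)$, and let
\[
\mbf G(x)=\prod_\ell\ \prod_{a=k+1}^{5k}\Big(\sum_{i\in S_\ell}x_i-a\Big).
\]
If $k<|x|\le5k$, then a factor with $\ell=0$ vanishes. If $|x|>5k$, choose $\ell$ with $2k<|x|2^{-\ell}\le4k$. By Lemma~\ref{lem:bern}, the sum $\sum_{i\in S_\ell}x_i$ is within $k$ of its mean except with probability $2e^{-k/9}$, and then $\mbf G(x)=0$.

On the other hand, $\mbf G$ has no zero of weight at most $k$. By Fact~\ref{fac:basic}, some polynomial $\mbf G'$ of degree at most $k$ equals $1/\mbf G$ at all points of weight at most $k$. Take $\mbf R=\mbf G\mbf G'$.
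\end{proof}

\subsection{Upper bound on $\pdeg_\eps(f)$}

\begin{proof}[Proof of Theorem~\ref{thm:ubd}]
Let $t=B(f)$ and $m=\log(1/\eps)$. We can write $f(x)=c+g_1(|x|)+g_2(n-|x|)$, where $c$ is a constant and $g_1,g_2$ vanish outside $[0,t-1]$. So it is enough to compute $g(|x|)$ with error $\eps/2$, for an arbitrary $g:\Z\to\Q$ that vanishes outside $[0,t-1]$.

Let $k=\lceil25m\rceil$, so that $4e^{-k/9}\le\eps/4$, and let $t'=\max\{t,k\}$. Take $\mbf Q$ from Lemma~\ref{lem:promise} with $W=4t'$ and error $\eps/4$. Take $\mbf R$ from Lemma~\ref{lem:gate}. Independently choose $S\sim k/(2t')$, and let $\hat x$ be $x$ with the coordinates outside $S$ set to $0$. Our polynomial is $\mbf Q(x)\mbf R(\hat x)$. There are three cases.
\begin{itemize}
\item If $|x|<t$, then $\E|\hat x|\le k/2$. By Lemma~\ref{lem:bern}, $|\hat x|\le k$ except with probability $2e^{-k/9}$. So $\mbf R(\hat x)=1$ and $\mbf Q(x)=g(|x|)$ except with probability $\eps/2$.
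\item If $t\le|x|\le4t'$, then $\mbf Q(x)=0$ except with probability $\eps/4$.
\item If $|x|>4t'$, then $\E|\hat x|>2k$. By Lemma~\ref{lem:bern}, $|\hat x|>k$ except with probability $2e^{-k/9}$. So $\mbf R(\hat x)=0$ except with probability $\eps/4$.
\end{itemize}
Since $m\le n$, the degree is $O(\sqrt{t'm}+k\log(2+n/k))=O(\sqrt{tm}+m\log(2n/m))$.
\end{proof}

\section{Lower Bounds}

Section~\ref{sec:expansion} proves the expansion bound for supports. Section~\ref{sec:or} deduces Theorem~\ref{thm:scales} and the lower bound for OR. Section~\ref{sec:layers}, which is independent of these two, handles the square-root term. We put the pieces together in Section~\ref{sec:final}.

\subsection{Expansion of the support of a polynomial}
\label{sec:expansion}

\begin{theorem}
\label{thm:expansion}
There is an absolute constant $C_1$ with the following property. If $A$ is the support of a non-zero polynomial of degree at most $d$ over $\F$, and $0<u\le1$, then
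\[
\E_{U\sim u}\ln\frac{|A^U|}{|A|}\le C_1\,d\,u^{1/3}.
\]
\end{theorem}

\subsubsection{Finding stable subsets}

\begin{lemma}
\label{lem:select}
Let $A$ be the support of a non-zero real polynomial $P$ of degree $d$, and let $U\subseteq[n]$. There is a random $(2d+1)$-stable set $E\subseteq A$ with the following property. If we draw $E$ and then draw $x$ uniformly from $E$, then $x$ lies in any given $U$-fibre with probability at most $(n+1)2^{|U|}/|A^U|$.
\end{lemma}

\begin{proof}
We first prove the following claim.
\begin{quote}
If $F$ is a union of $U$-fibres and $(n+1)|F|<|A^U|$, then $A\setminus F$ contains a $(2d+1)$-stable set.
\end{quote}
Let $G_0=\{0,1\}^n\setminus F$, and minimize $\beta(G)-|G|$ over all $G\subseteq G_0$. By submodularity, a union of minimizers is a minimizer. Let $G$ be the largest one. Translations by vectors supported in $U$ preserve both $G_0$ and the objective, so they preserve $G$. Thus $G$ is a union of $U$-fibres. By items 1 and 2 of Lemma~\ref{lem:beta},
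\[
-|G|\le\beta(G)-|G|\le\beta(G_0)-|G_0|\le n|F|-(2^n-|F|).
\]
Therefore $2^n-|G|\le(n+1)|F|<|A^U|$. It follows that $G$ meets $A^U$, and hence that $E:=G\cap A$ is non-empty.

Let $r_k=h_k(G)-h_k(G\setminus E)$. This is the dimension of the space of functions on $G$ that are restrictions of polynomials of degree at most $k$ and vanish outside $E$. So $0\le r_k\le|E|$. On $G$, the polynomial $P$ is non-zero exactly on $E$. Multiplication by $P$ therefore shows that $h_k(E)\le r_{k+d}$. Summing over $k$ gives
\[
\sum_{k=0}^{n-1}h_k(E)\le\sum_{k=0}^{n-1}r_k+d|E|,
\]
that is,
\[
\beta(E)\le\beta(G)-\beta(G\setminus E)+2d|E|.
\]
Since $G$ is a minimizer, $\beta(G)-\beta(G\setminus E)\le|E|$. So $E$ is $(2d+1)$-stable, which proves the claim.

Now we build a measure $\nu$ on $A$, starting from $\nu=0$. Call a fibre \emph{full} if its mass is $1$, and let $F$ be the union of the full fibres. As long as $(n+1)|F|<|A^U|$, take the stable set given by the claim. Add to $\nu$ the largest multiple of the uniform measure on this set that leaves every fibre with mass at most $1$. Each step fills a new fibre, so the process stops. At the end, the total mass is at least the number of full fibres, which is at least $|A^U|/((n+1)2^{|U|})$. Normalizing $\nu$ gives the required mixture.
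\end{proof}

\subsubsection{Entropy of stable sets}

The next lemma bounds the effect of erasures in terms of the probability of remaining in $E$ under noise. Comparisons between noise and erasures, in the other direction, were developed by Samorodnitsky~\cite{Sam}. The hybrid argument is the standard way to tensorize a comparison of channels (see~\cite{PW}).

\begin{lemma}
\label{lem:noise}
Let $x$ be uniform on a non-empty set $E$. Let $0<\rho<1$ and $\delta=(1-\rho^2)/(1+\rho^2)$. Then
\[
\Delta_\delta(x)\le-2\E\ln\big(\Ns_\rho\mbf 1_E\big)(x).
\]
\end{lemma}

\begin{proof}
We first show that any jointly distributed bits $a,a'$ satisfy
\begin{equation}
\label{eq:onebit}
\D(a')\le(1-\delta)\D(a)+2\,\KL\big(a'\,|\,a\,\|\,\Ns_\rho(a,\cdot)\big).
\end{equation}
Let $g\ge0$ be such that $g^2$ is the density of $a'$ with respect to the uniform distribution. Then $\|g\|_2=1$ and $\D(a')=2\E\ln g(a')$. Applying (\ref{eq:var}) for each value of $a$ gives
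\[
\E\ln g(a')\le\KL\big(a'\,|\,a\,\|\,\Ns_\rho(a,\cdot)\big)+\E\ln(\Ns_\rho g)(a).
\]
With $q=1+\rho^{-2}$, another application of (\ref{eq:var}) and Lemma~\ref{lem:bonami} give
\[
q\E\ln(\Ns_\rho g)(a)\le\D(a)+\ln\|\Ns_\rho g\|_q^q\le\D(a).
\]
Since $2/q=1-\delta$, this proves (\ref{eq:onebit}).

Given $x$, draw $x'$ from $\Ns_\rho(x,\cdot)$ conditioned on $x'\in E$. Then
\[
\KL\big(x'\,|\,x\,\|\,\Ns_\rho(x,\cdot)\big)=-\E\ln(\Ns_\rho\mbf 1_E)(x)=:\eta .
\]
Also $\D(x')\ge\D(x)$, because $x'$ takes values in $E$. Let $V\sim\delta$ be independent of $(x,x')$, and let $Y$ be $x$ with $V$ erased.

Apply (\ref{eq:hybrid}) to $Z=x'$ with the uniform reference measure and to $Z'=Y$ with the reference measure $\pi_\delta$. Here $O_i=(x'_{<i},Y_{>i})$. The event $i\in V$ is independent of $(x_i,O_i)$, so $\KL(Y_i\,|\,O_i\,\|\,\pi_\delta)=(1-\delta)\D(x_i\,|\,O_i)$. Using (\ref{eq:erase}), and then (\ref{eq:onebit}) for each value of $O_i$, we get
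\begin{align*}
\Delta_\delta(x)&\le\D(x')-\KL(Y\,\|\,\pi_\delta^n)\\
&\le2\sum_i\KL\big(x'_i\,|\,x_i,O_i\,\|\,\Ns_\rho(x_i,\cdot)\big)\\
&\le2\sum_i\KL\big(x'_i\,|\,x,x'_{<i}\,\|\,\Ns_\rho(x_i,\cdot)\big)=2\eta .
\end{align*}
The last inequality holds by convexity, since $(x_i,O_i)$ is a function of $(x,x'_{<i},V)$ and $V$ is independent of $(x,x')$. The final equality is the chain rule.
\end{proof}

The following lemma is where it matters that the Hilbert function is taken in characteristic $0$.

\begin{lemma}
\label{lem:det}
Let $x$ be uniform on a $\kappa$-stable set $E$, and let $0<\delta\le1/16$. Then $\Delta_\delta(x)\le C_0\kappa\sqrt\delta$, where $C_0=400\pi$.
\end{lemma}

\begin{proof}
Consider the principal submatrix of $\Ns_z$ indexed by $E$. By the Cauchy--Binet formula, its determinant is
\[
2^{-n|E|}\sum_{\mc S}\Big(\det\big(\chi_S(a)\big)_{S\in\mc S,\,a\in E}\Big)^2\,z^{\sum_{S\in\mc S}|S|},
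\]
where $\mc S$ runs over the families of $|E|$ subsets of $[n]$. If $\mc S$ contributes a non-zero term, then $\{\chi_S\}_{S\in\mc S}$ restricts to a basis of $\R^E$. So does $\{\chi_{S^c}\}_{S\in\mc S}$, as we see on multiplying by $\chi_{[n]}$. Hence
\[
\sigma(E)\le\sum_{S\in\mc S}|S|\le n|E|-\sigma(E).
\]
By (\ref{eq:sigma}), the determinant equals $z^{\sigma(E)}\Gamma(z)$ for a polynomial $\Gamma$ of degree at most $\beta(E)$ with non-negative coefficients. Since $\Ns_1$ is the identity, $\Gamma(1)=1$. It follows that $|\Gamma|\le1$ on the unit circle, and that $\Gamma(r)\ge r^{\beta(E)}$ for $0<r\le1$.

Put $\tau=\sqrt\delta\le1/4$, and let $\theta\in[3\tau,4\tau]$. We have $|\Ns_{e^{\mathrm i\theta}}(a,b)|^2=\Ns_{\cos\theta}(a,b)$. Hadamard's inequality therefore gives
\[
|\Gamma(e^{\mathrm i\theta})|^2\le\prod_{a\in E}\big(\Ns_{\cos\theta}\mbf 1_E\big)(a).
\]
As $0<\theta\le1$, we have $0<\cos\theta<1$ and
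\[
\frac{1-\cos^2\theta}{1+\cos^2\theta}\ge\frac{\sin^2\theta}{2}\ge\frac{\theta^2}8\ge\delta .
\]
By Lemma~\ref{lem:noise} and the monotonicity of $\Delta_\delta$ in $\delta$, we conclude that
\begin{equation}
\label{eq:arc}
\ln|\Gamma(e^{\mathrm i\theta})|\le-\frac{|E|}4\,\Delta_\delta(x)\qquad\text{for all }\theta\in[3\tau,4\tau].
\end{equation}

Let $r=1-\tau$. Since $\ln|\Gamma|$ is subharmonic,
\[
\ln\Gamma(r)\le\frac1{2\pi}\int_0^{2\pi}\frac{1-r^2}{|e^{\mathrm i\theta}-r|^2}\,\ln|\Gamma(e^{\mathrm i\theta})|\,d\theta .
\]
The integrand is nowhere positive. On $[3\tau,4\tau]$, the Poisson kernel is at least $\tau/(5\tau)^2$. Together with (\ref{eq:arc}), this gives
\[
-2\tau\beta(E)\le\beta(E)\ln r\le\ln\Gamma(r)\le-\frac{|E|}{200\pi}\,\Delta_\delta(x).
\]
The lemma follows because $\beta(E)\le\kappa|E|$.
\end{proof}

The \emph{bias} of a random bit is the absolute value of the difference between the probabilities of $0$ and $1$.

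\begin{lemma}
\label{lem:bias}
Let $x$ be uniform on a $\kappa$-stable set $E$, and let $V\sim\delta$ be independent of $x$, where $0<\delta\le1/16$. Let $b_i$ be the bias of $x_i$ conditioned on $V\setminus\{i\}$ and on the coordinates of $x$ outside $V\cup\{i\}$. Then
\[
\sum_i\E b_i\le\frac\kappa\delta\qquad\text{and}\qquad\frac\delta2\sum_i\E b_i^2\le C_0\kappa\sqrt\delta .
\]
\end{lemma}

\begin{proof}
The variable $b_i$ is independent of the event $i\in V$. On this event, it is the bias of $x_i$ given $V$ and $x_{V^c}$. So items 2 and 3 of Lemma~\ref{lem:beta} give
\[
\delta\sum_i\E b_i=\E\sum_{i\in V}b_i=\E\nolimits_V\frac1{|E|}\sum_y\sum_{i\in V}\Big|\sum_{z\in E_y}(-1)^{z_i}\Big|\le\frac{\beta(E)}{|E|}\le\kappa .
\]
By Pinsker's inequality, a bit $a$ of bias $b$ has $\D(a)\ge b^2/2$. By the subadditivity of entropy,
\[
\frac\delta2\sum_i\E b_i^2=\E\sum_{i\in V}\frac{b_i^2}2\le\E\nolimits_V\sum_{i\in V}\D(x_i\,|\,x_{V^c})\le\Delta_\delta(x).
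\]
Now apply Lemma~\ref{lem:det}.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:expansion}}

By Fact~\ref{fac:basic}, we may assume that $A=\supp(P)$ for a rational polynomial $P$ of degree $d$. The same fact shows that $\ln(|A^U|/|A|)\le d\ln2$ for all $U$, which settles the case $u>1/64$. So let $u\le1/64$, and put $\delta=u^{2/3}\le1/16$ and $\kappa=2d+1$.

Draw $U\sim u$. Then draw $E$ according to Lemma~\ref{lem:select} for this $U$, and draw $x$ uniformly from $E$. Let $V\sim\delta$ be independent of $(U,E,x)$. Let $Y$ be $x$ with $V$ erased, and let $Y'$ be $x$ with $U\cup V$ erased. Put $\delta'=\delta+u-\delta u$. We prove three estimates.

\subparagraph*{The divergence of $Y$ is large.} Since $x\in A$, we have $\D(x)\ge\ln(2^n/|A|)$. Conditioning on $E$ cannot increase $H(x_V\,|\,x_{V^c})$, so Lemma~\ref{lem:det} gives $\Delta_\delta(x)\le C_0\kappa\sqrt\delta$. By (\ref{eq:erase}),
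\begin{equation}
\label{eq:Y}
\KL(Y\,\|\,\pi_\delta^n)\ge\ln\frac{2^n}{|A|}-C_0\kappa\sqrt\delta .
\end{equation}

\subparagraph*{The divergence of $Y'$ is small.} Let $Y''$ be $x$ with only $U$ erased. Its set of erased coordinates has the same law as under $\pi_u^n$. Given $U$, Lemma~\ref{lem:select} shows that the entropy of $x_{U^c}$ is at least $\ln\big(|A^U|/((n+1)2^{|U|})\big)$. Hence
\[
\KL(Y''\,\|\,\pi_u^n)\le\E\nolimits_U\ln\frac{2^n}{|A^U|}+\ln(n+1).
\]
Erasing $V$ turns $Y''$ into $Y'$ and turns $\pi_u^n$ into $\pi_{\delta'}^n$. By data processing,
\begin{equation}
\label{eq:Yprime}
\KL(Y'\,\|\,\pi_{\delta'}^n)\le\E\nolimits_U\ln\frac{2^n}{|A^U|}+\ln(n+1).
\end{equation}

\subparagraph*{Comparing $Y$ with $Y'$.} We apply (\ref{eq:hybrid}) with $O_i=(Y_{<i},Y'_{>i})$. Fix $i$, and condition on a value of $O_i$ for the rest of this paragraph. Let $(p_0,p_1)$ be the conditional law of $x_i$, and let $b=|p_0-p_1|$ be its bias. Define
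\[
\phi(0)=\ln(2p_0),\qquad\phi(1)=\ln(2p_1),\qquad\phi(*)=\ln(1+b)=\max\{\phi(0),\phi(1)\}.
\]
The event $i\in V$ still has probability $\delta$ and is independent of $x_i$. Therefore
\[
\E\phi(Y_i)=\KL(Y_i\,\|\,\pi_\delta)+\delta\ln(1+b).
\]
The symbol $Y'_i$ is either $Y_i$ or $*$, so $\phi(Y'_i)\ge\phi(Y_i)$, however $U$ is correlated with $x$. Moreover, $\E_{\pi_{\delta'}}e^\phi=1+\delta'b$. By (\ref{eq:var}),
\[
\KL(Y_i\,\|\,\pi_\delta)-\KL(Y'_i\,\|\,\pi_{\delta'})\le\ln(1+\delta'b)-\delta\ln(1+b)\le ub+\frac\delta2b^2,
\]
where we used $\ln(1+\delta'b)\le(\delta+u)b$ and $\ln(1+b)\ge b-b^2/2$.

Now we average over $O_i$. It is a function of $U$, of $V\setminus\{i\}$, and of the coordinates of $x$ outside $V\cup\{i\}$. If we condition on all of these and also on $E$, then the bias of $x_i$ is the quantity $b_i$ of Lemma~\ref{lem:bias} for the set $E$. By Jensen's inequality, $\E b\le\E b_i$ and $\E b^2\le\E b_i^2$. Summing over $i$ and applying Lemma~\ref{lem:bias} for each $E$, we obtain
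\begin{equation}
\label{eq:compare}
\KL(Y\,\|\,\pi_\delta^n)-\KL(Y'\,\|\,\pi_{\delta'}^n)\le\frac{\kappa u}\delta+C_0\kappa\sqrt\delta .
\end{equation}

\subparagraph*{Conclusion.} We have $u/\delta=\sqrt\delta=u^{1/3}$. So (\ref{eq:Y}), (\ref{eq:Yprime}) and (\ref{eq:compare}) give
\[
\E\nolimits_U\ln\frac{|A^U|}{|A|}\le(2C_0+1)(2d+1)u^{1/3}+\ln(n+1).
\]
Apply this to the product of $k$ copies of $P$ on disjoint sets of variables. The left side is multiplied by $k$, while $d$ and $n$ become $kd$ and $kn$. Dividing by $k$ and letting $k\to\infty$ proves the theorem with $C_1=4C_0+2$.\qed

\subsection{Lower bound on $\pdeg_\eps(\OR_n)$}
\label{sec:or}

We identify a multilinear monomial with its set of variables. For $I\subseteq[n]$, let $\partial_IQ$ be the derivative of a multilinear polynomial $Q$ with respect to all the variables in $I$. The value $\partial_IQ(x)$ is a signed sum of the values of $Q$ on the $I$-fibre of $x$. Hence
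\begin{equation}
\label{eq:deriv}
\supp(\partial_IQ)\subseteq\supp(Q)^I .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:scales}]
Let $S_0=[n]$, and obtain $S_{\ell+1}$ from $S_\ell$ by keeping each element independently with probability $1/2$. Let $\lambda(i)=\max\{\ell:i\in S_\ell\}$, which is finite almost surely. Let $P_\ell$ be the polynomial on $\{0,1\}^{S_\ell}$ obtained from $P$ by setting the other variables to $0$. It is non-zero, because $P(0)\ne0$.

Let $\alpha_\ell=|\supp(P_\ell)|/2^{|S_\ell|}$. Then $\E\alpha_\ell=\Pr_{x\sim\mu_{2^{-\ell-1}}}[P(x)\ne0]$. By Jensen's inequality, it is enough to prove that
\begin{equation}
\label{eq:goal}
\sum_{\ell\ge0}\E\ln(1/\alpha_\ell)=O(d).
\end{equation}

\subparagraph*{A potential function.} Let $\gamma=2^{-1/6}$, and put $S_{-1}=[n]$ and $P_{-1}=P$. For $\ell\ge-1$ and $T\subseteq S_\ell$, define
\[
\wt_\ell(T)=\sum_{i\in T}\big(2-\gamma^{\lambda(i)-\ell}\big),
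\]
so that $|T|\le\wt_\ell(T)\le2|T|$. Among the monomials of $P_\ell$, let $T_\ell$ be one that maximizes $\wt_\ell$, with ties broken by a fixed rule. Put
\[
\Phi_\ell=\wt_\ell(T_\ell)\in[0,2d],\qquad M_\ell=\sum_{i\in T_\ell}\gamma^{\lambda(i)-\ell}.
\]
For $\ell\ge0$, the set $T_\ell$ is also a monomial of $P_{\ell-1}$. Hence
\[
\Phi_{\ell-1}\ge\wt_{\ell-1}(T_\ell)=\Phi_\ell+(1-\gamma)M_\ell ,
\]
and so $\sum_{\ell\ge0}M_\ell\le2d/(1-\gamma)$. Thus (\ref{eq:goal}) will follow once we show that, for every $\ell\ge0$ and every value of $S_\ell$,
\begin{equation}
\label{eq:onescale}
\ln(1/\alpha_\ell)=O\big(\E[M_\ell\,|\,S_\ell]\big).
\end{equation}

\subparagraph*{Differentiating one scale at a time.} Fix $\ell$ and condition on $S=S_\ell$. From now on, supports are taken in $\{0,1\}^S$. Write $Q=P_\ell$, $T=T_\ell$ and $W=\E[M_\ell\,|\,S]$. If $Q$ is constant, then (\ref{eq:onescale}) is trivial. Otherwise $T$ is never empty, and so $W>0$.

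Put $d_j=6W\gamma^{-j}$, and choose $J\ge1$ with $d_J\ge d$. These numbers depend only on $S$. Let $U_J=\emptyset$, and for $0\le j<J$ let
\[
U_j=S_{\ell+j},\qquad R_j=U_j\setminus U_{j+1}.
\]
We reveal these sets in the order $U_{J-1},U_{J-2},\ldots,U_0=S$. Given $U_{j+1},\ldots,U_J$, the elements of $S\setminus U_{j+1}$ belong to $R_j$ independently, each with probability at most $2^{-j}$. Indeed, this probability is $2^{-j}$ if $j=J-1$, and it is $2^{-j-1}/(1-2^{-j-1})$ otherwise.

Define families of polynomials by $\mc Q_J=\{Q\}$ and, for $0\le j<J$,
\[
\mc Q_j=\big\{\partial_IQ'\ :\ Q'\in\mc Q_{j+1},\ I\subseteq R_j,\ \partial_IQ'\ne0,\ \deg(\partial_IQ')\le d_j\big\}.
\]
Let $A_j$ be the union of the supports of the members of $\mc Q_j$. By (\ref{eq:deriv}), $A_j\subseteq A_{j+1}^{R_j}$. Define
\[
X_j=\ln\frac{|A_{j+1}^{R_j}|}{|A_{j+1}|}\ge0
\]
if $A_{j+1}\ne\emptyset$, and $X_j=0$ otherwise.

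The set $A_{j+1}$ is determined by $U_{j+1},\ldots,U_J$. By Fact~\ref{fac:basic}, it is the support of a single polynomial of degree at most $d_{j+1}$. Given $U_{j+1},\ldots,U_J$, we can couple $R_j$ so that it is contained in a $2^{-j}$-random subset of $S$. Since $A^U$ grows with $U$, Theorem~\ref{thm:expansion} gives
\[
\E X_j\le C_1d_{j+1}2^{-j/3}=6C_1W\gamma^{j-1}.
\]
So $\E\sum_jX_j\le C_2W$ for an absolute constant $C_2$. By Markov's inequality, there is an outcome in which both
\[
\sum_jX_j\le3C_2W\qquad\text{and}\qquad M_\ell\le3W .
\]
Fix such an outcome.

For $0\le j\le J$, let $Q_j=\partial_{T\cap U_j}Q$. This polynomial is non-zero, since it contains the monomial $T\setminus U_j$. Let $j<J$, and let $T'$ be any monomial of $Q_j$. The disjoint union $T'\cup(T\cap U_j)$ is a monomial of $Q$, so its weight is at most that of $T$. Hence
\begin{equation}
\label{eq:degQ}
|T'|\le\wt_\ell(T')\le\wt_\ell(T\setminus U_j)\le2|T\setminus U_j| .
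\end{equation}
Each $i\in T\setminus U_j$ has $\lambda(i)-\ell<j$, and so contributes at least $\gamma^j$ to $M_\ell$. It follows that $\deg Q_j\le2M_\ell\gamma^{-j}\le d_j$.

Now $Q_J=Q$ and $Q_j=\partial_{T\cap R_j}Q_{j+1}$. By downward induction, $Q_j\in\mc Q_j$ for every $j$. In particular, no $A_j$ is empty. For $j=0$, inequality (\ref{eq:degQ}) shows that $Q_0$ is a non-zero constant, so $A_0=\{0,1\}^S$. We conclude that
\[
\ln(1/\alpha_\ell)=\ln\frac{|A_0|}{|A_J|}\le\sum_jX_j\le3C_2W .
\]
Both ends of this inequality depend only on $S$. This proves (\ref{eq:onescale}) and the theorem.
\end{proof}

\begin{corollary}
\label{cor:or}
If $\eps=2^{-m}\in[2^{-n},1/3]$, then $\pdeg_\eps(\OR_n)=\Omega(m\log(2n/m))$.
\end{corollary}

\begin{proof}
Let $\mbf P$ be an $\eps$-error probabilistic polynomial for $\OR_n$ of degree at most $d$. Let $\mbf Q$ be $1-\mbf P$, conditioned on the event $\mbf P(0)=0$. This event has probability at least $2/3$. So $\mbf Q(0)=1$ always, and $\Pr[\mbf Q(x)\ne0]\le3\eps/2$ for every $x\ne0$.

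Let $L=\lfloor\log(2n/m)\rfloor\ge1$. For $1\le\ell\le L$, the origin has $\mu_{2^{-\ell}}$-measure at most $e^{-n2^{-\ell}}\le e^{-m/2}$. Hence
\[
\E\nolimits_{\mbf Q}\ \Pr_{x\sim\mu_{2^{-\ell}}}[\mbf Q(x)\ne0]\le e^{-m/2}+\tfrac32\cdot2^{-m}\le e^{-cm}
\]
for an absolute constant $c>0$. (The middle expression is less than $0.96$ for $m\ge\log3$, and it decays exponentially.) Apply Theorem~\ref{thm:scales} to each outcome of $\mbf Q$ and take expectations. Jensen's inequality gives $cmL=O(d)$.
\end{proof}

\subsection{Lower bound from the middle layers}
\label{sec:layers}

A symmetric polynomial that vanishes on $r$ layers of the cube, but not on all of them, has degree at least $r$. The next lemma is a robust form of this observation that does not assume symmetry. It plays the role that the robust Heged\H{u}s lemma plays in~\cite{Sri}.

\begin{lemma}
\label{lem:layers}
Let $r\ge1$ and $N\ge8r$ be integers, and let $s=\lfloor N/2\rfloor-2r$. Let $P$ be a rational polynomial of degree $d\le r$ in $N$ variables, and let $A_w$ be the set of points of weight $w$ in its support. Suppose that the interval $[N/2-r,N/2+r]$ contains an integer $w_0$ and a set $Z$ of $r$ integers such that
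\[
|A_{w_0}|\ge\frac12\binom N{w_0}\qquad\text{and}\qquad\sum_{w\in Z}|A_w|\le\frac r4\binom Ns .
\]
Then $d\ge r/2-N/(4r)$.
\end{lemma}

\begin{proof}
Let $\mc P_k$ be the space of real functions of degree at most $k$ on $\{0,1\}^N$, and let $e=x_1+\cdots+x_N$. For $1\le k\le N/2$, consider the map that sends a homogeneous multilinear $\phi$ of degree $k-1$ to the degree-$k$ part of the multilinearization of $e\phi$. Its matrix is an inclusion matrix, so it is injective by Lemma~\ref{lem:GK}. Let $H_k$ be a complement of its image among the homogeneous multilinear polynomials of degree $k$, and let $H_0$ be the space of constants. Then $H_{\le k}:=H_0\oplus\cdots\oplus H_k$ has dimension $\binom Nk$. Also $\mc P_k=\mc P_{k-1}+e\mc P_{k-1}+H_k$, so by induction
\begin{equation}
\label{eq:decomp}
\mc P_k=\sum_{i+j\le k}e^jH_i .
\end{equation}

Let $w\in[N/2-r,N/2+r]$ be an integer and let $k\le s+d$. Then $k\le w\le N-k$. By Lemma~\ref{lem:GK}, the restriction $\mc P_k|_w$ of $\mc P_k$ to the layer of weight $w$ has dimension at least $\binom Nk$. By (\ref{eq:decomp}), it is spanned by $H_{\le k}$, because $e$ is constant on the layer. So restriction is an isomorphism from $H_{\le k}$ onto $\mc P_k|_w$.

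Fix a basis of each $H_i$. For each basis element $\phi$ of $H_{\le s}$, use (\ref{eq:decomp}) to write
\[
P\phi=\sum_\psi M_{\psi\phi}(e)\,\psi ,
\]
where $\psi$ runs over the basis of $H_{\le s+d}$, and $M_{\psi\phi}$ is a univariate polynomial of degree at most $s+d-\deg\psi$. For $w$ as above, $M(w)$ is the matrix of multiplication by $P$ from $\mc P_s|_w$ to $\mc P_{s+d}|_w$. Hence
\[
\mathrm{rank}\,M(w)=h_s(A_w)\le|A_w| .
\]

Let $\varrho=\mathrm{rank}\,M(w_0)$. The layer of weight $w_0$ contains $\binom Ns$ points at which the evaluation functionals on $\mc P_s$ are independent. Permuting the coordinates preserves this independence, and a random permutation moves at least half of these points into $A_{w_0}$ on average. So $\varrho\ge\frac12\binom Ns$.

Choose a $\varrho\times\varrho$ minor $\Xi$ of $M$ with $\Xi(w_0)\ne0$. It is a non-zero univariate polynomial. Summing the degree bounds over its rows gives
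\[
\deg\Xi\le\varrho d+\sum_{i<s}(s-i)\dim H_i=\varrho d+\sum_{k<s}\binom Nk .
\]
Comparison with a geometric series of ratio $s/(N-s)$ shows that
\[
\sum_{k<s}\binom Nk\le\frac{s}{N-2s}\binom Ns\le\frac N{8r}\binom Ns\le\frac{\varrho N}{4r}.
\]
The determinant of a square polynomial matrix vanishes at a point to order at least the corank there. So $\Xi$ vanishes at each $w\in Z$ to order at least $\varrho-|A_w|$, and
\[
\deg\Xi\ge r\varrho-\frac r4\binom Ns\ge\frac{r\varrho}2 .
\]
Comparing the two bounds on $\deg\Xi$ proves the lemma.
\end{proof}

\begin{lemma}
\label{lem:sqrt}
Let $N=2t-1$, and let $f$ be a symmetric Boolean function of $N$ variables with $\spec f(t-1)\ne\spec f(t)$. If $\eps=2^{-m}\le1/3$, then $\pdeg_\eps(f)=\Omega\big(\sqrt{t\min\{m,t\}}\big)$.
\end{lemma}

\begin{proof}
If $N<1600$, it is enough to note that a non-constant function has probabilistic degree at least $1$. So let $N\ge1600$. We may assume that $m\ge1600$ by error reduction, and that $m\le N$ by increasing the error.

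Let $r=\lfloor\sqrt{Nm}/20\rfloor$. Then $\sqrt{Nm}/40\le r\le N/20$, and in particular $r^2\ge N$. With $s=\lfloor N/2\rfloor-2r$, we have $s\ge N/8$ and $N-2s\le5r$. Therefore
\begin{equation}
\label{eq:ratio}
\binom N{\lfloor N/2\rfloor}\Big/\binom Ns\le\Big(\frac{N-s}s\Big)^{2r}\le\Big(1+\frac{40r}N\Big)^{2r}\le e^{m/5}\le2^{m/2}.
\end{equation}

The interval $[N/2-r,N/2+r]$ contains $2r$ integers. After negating $f$ if necessary, $\spec f$ vanishes on a set $Z$ of $r$ of them. It equals $1$ at some $w_0\in\{t-1,t\}$.

Let $\mbf P$ be an $\eps$-error probabilistic polynomial for $f$, and define $A_w$ from its support as in Lemma~\ref{lem:layers}. By (\ref{eq:ratio}), $\E\sum_{w\in Z}|A_w|\le r2^{-m/2}\binom Ns$. The expected fraction of the layer $w_0$ that lies outside $A_{w_0}$ is at most $\eps$. By Markov's inequality, both support conditions of Lemma~\ref{lem:layers} hold except with probability $4\cdot2^{-m/2}+2\eps<1$.

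Fix an outcome for which they hold, and use Fact~\ref{fac:basic} to replace it by a rational polynomial with the same support and no larger degree. This degree is either greater than $r$ or, by Lemma~\ref{lem:layers}, at least $r/2-N/(4r)\ge r/4$. In both cases it is $\Omega(\sqrt{Nm})$.
\end{proof}

\subsection{Lower bound on $\pdeg_\eps(f)$}
\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:lbd}]
Let $t=B(f)$ and $m=\log(1/\eps)\le n$. The spectrum of $f$ is constant on $[t,n-t]$ but not on $[t-1,n-t+1]$. After negating all the inputs if necessary, we have $\spec f(t-1)\ne\spec f(t)$. Set all but $2t-1$ variables to $0$. Lemma~\ref{lem:sqrt} then gives
\begin{equation}
\label{eq:sqrt}
\pdeg_\eps(f)=\Omega\big(\sqrt{t\min\{m,t\}}\big).
\end{equation}

Suppose first that $t>n/3$. Then (\ref{eq:sqrt}) is $\Omega(\sqrt{nm})$. This is enough, because $\sqrt{tm}+m\log(2n/m)=O(\sqrt{nm})$.

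Now suppose that $t\le n/3$. Set $t-1$ variables to $1$ and $t$ variables to $0$. On the remaining $n'=n-2t+1\ge n/3+1$ variables, $f$ becomes $\OR_{n'}$ or its negation. Apply Corollary~\ref{cor:or} with $m'=\min\{m,n'\}$. Since $m'\ge m/3$ and $\log(2n'/m')\ge\frac13\log(2n/m)$, we obtain
\begin{equation}
\label{eq:orterm}
\pdeg_\eps(f)=\Omega(m\log(2n/m)).
\end{equation}
If $m\le t$, then (\ref{eq:sqrt}) and (\ref{eq:orterm}) are the two terms of the theorem. If $m>t$, then $\sqrt{tm}\le m$, and (\ref{eq:orterm}) alone suffices.
\end{proof}

\end{document}
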